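# Sharp $L^p$ Fourier decay for Frostman measures on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be an $s$-Frostman measure on a planar $C^2$ graph with non-vanishing curvature. We prove that, for all $0\le s\le 1$ and $p\ge2$,
$$\int_{B_R}|\hat\mu|^p\lesssim_\epsilon R^{2-\min\{ps/2,\;3s,\;1+s\}+\epsilon}.$$
On the parabola the exponent is sharp for every pair $(s,p)$. The case $p=6$ settles the $L^6$ problem of Orponen and of Orponen–Puliatti–Pyörälä. It gives the sharp bound $\dim_H(E+E+E)\ge\min\{3\dim_HE,\,1+\dim_HE\}$ for every non-empty Borel subset $E$ of the curve. These results follow from a new decoupling-type inequality for arbitrary functions with Fourier support near the curve. The proof couples wave packets at different scales by a network flow, and then applies the Furstenberg set theorem to the entropies of the resulting random chain.

## 1. Introduction

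Throughout, $\Gamma=\{(\xi,\Phi(\xi)):0\le\xi\le1\}$, where $\Phi\in C^2([0,1])$ and $\Phi''$ does not vanish. Other compact parameter intervals reduce to this one by an affine change of variables. All constants may depend on $\Phi$. A Borel measure $\mu$ is *$s$-Frostman* if $\mu(B(y,r))\le r^s$ for all $y$ and $r>0$. We write $B_R=B(0,R)$.

Orponen [O] raised the problem of finding the largest $e=e(s,p)$ such that
$$\int_{B_R}|\hat\mu|^p\lesssim_\epsilon R^{2-e+\epsilon}$$
for all $s$-Frostman measures on the parabola. The central case is $p=6$, which controls triple sums.

### Previous results

- Orponen [O] proved $e(s,4)=2s$, and $e(s,p)>2s$ for $p>4$ and $0<s<1$. He showed that $e\le\min\{3s,1+s\}$ and conjectured that this value is approached for large $p$. Dasu and Demeter [DD] extended the small gain at $p=6$ to other curves.
- Orponen, Puliatti and Pyörälä [OPP] proved the large-$p$ conjecture. They also proved $e(s,6)=1+s$ for $s\ge2/3$, and $\dim_H(E+E+E)\ge\min\{5s/2,1+s\}$ when $\dim_HE=s$. See [Y] and [OPY] for general curves. Question 1 of [OPP] asks whether $e(s,6)=\min\{3s,1+s\}$ for all $s$.
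- Demeter and Wang [DW] proved $e(s,6)\ge9s/4$ for $s\le1/2$. The best known bound for $s<2/3$ was $e(s,6)\ge5s/2$. It is due to Demeter and O'Regan [DO] for the parabola, and to O'Regan, Wu and Yi [OWY] for $C^3$ curves.
- Orponen and Shmerkin [OS2] proved $\dim_H(E+E+E)=3s$ for Ahlfors $s$-regular subsets of the parabola with $s\le1/2$. They record the case of general Borel sets as a conjecture.
- Cushman, Demeter and Wu [CDW] solved the discrete analogue, which counts exact solutions of $y_1+y_2+y_3=y_4+y_5+y_6$ in a finite subset of a convex curve. The fractal problem requires counting approximate solutions.

### New results

**Theorem 1.** Let $0\le s\le1$, $2\le p<\infty$ and $\epsilon>0$. Every $s$-Frostman measure $\mu$ on $\Gamma$ satisfies
$$\int_{B_R}|\hat\mu|^p\le C_{\Phi,p,\epsilon}\,R^{2-\min\{ps/2,\;3s,\;1+s\}+\epsilon},\qquad R\ge1 .$$
For the parabola, the exponent is optimal for every $s$ and $p$.

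Thus the limiting value $\min\{3s,1+s\}$ is reached at $p=\min\{6,\,2+2/s\}$.

**Corollary 2.**

(a) If $E_1,E_2,E_3\subset\Gamma$ are non-empty Borel sets of Hausdorff dimensions $s_1,s_2,s_3$, then $\dim_H(E_1+E_2+E_3)\ge\sum_i\min\{s_i,(1+s_i)/3\}$. In particular,
$$\dim_H(E+E+E)\ge\min\{3\dim_HE,\ 1+\dim_HE\}.$$
The last bound is sharp for every $\Gamma$ and every value of $\dim_HE$.

(b) Let $P\subset\Gamma$ satisfy $|P\cap B(y,r)|\le C(r/\delta)^s$ for all $y$ and all $r\ge\delta$. Then
$$|\{(y_1,\dots,y_6)\in P^6:|y_1+y_2+y_3-y_4-y_5-y_6|\le\delta\}|\lesssim_{C,\epsilon}\delta^{-\epsilon}\big(\delta^{-3s}+\delta^{1-5s}\big).$$

We deduce these from an inequality with no fractal hypothesis. Let $f\in L^2(\mathbb R^2)$ have Fourier support in
$$\Gamma_R=\{(\xi,\zeta):0\le\xi\le1,\ |\zeta-\Phi(\xi)|\le1/R\}.$$
For a dyadic interval $\theta\subset[0,1)$ with left endpoint $\xi_\theta$, put $\widehat{f_\theta}=\hat f\,1_{\theta\times\mathbb R}$ and $v_\theta=\Phi'(\xi_\theta)$. Define
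$$\|(x,t)\|_\theta=|\theta|\,|x+v_\theta t|+\max\{|\theta|^2,R^{-1}\}\,|t|,\qquad f_\theta^*(z)=\sup_{z'}\frac{|f_\theta(z')|}{(1+\|z-z'\|_\theta)^{100}}.$$
So $f_\theta^*$ is a locally constant majorant of $|f_\theta|$, and $f_\theta^*\le\|f_\theta\|_\infty$. For dyadic numbers $w\le r\le1$, let
$$S_{r,w}(f)=\max_{|J|=r}\ \sup_z\Big(\sum_{\theta\subset J,\ |\theta|=w}f_\theta^*(z)^2\Big)^{1/2},$$
where $J$ and $\theta$ are dyadic intervals.

**Theorem 3.** For $2\le p\le6$, $\epsilon>0$, $R\ge 1$ and $f$ as above,
$$\int|f|^p\le C_{\Phi,p,\epsilon}R^\epsilon M_p(f)\int|f|^2,\qquad\text{where}\quad M_p(f)=\max_{\substack{w\le r\le1\\ rw\ge1/R}}\frac{S_{r,w}(f)^{p-2}}{R\,r\,w}.$$

For comparison, the Guth–Maldague–Wang form of decoupling [GMW] bounds $\int|f|^6$ by $R^\epsilon\big(\sum_{|\theta|=R^{-1/2}}\|f_\theta\|_\infty^2\big)^2\int|f|^2$. In Theorem 3 the corresponding term, $r=1$ and $w=R^{-1/2}$, carries an extra factor $R^{-1/2}$. The other terms detect concentration at other scales.

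### Outline and sources of ideas

We follow a point where $f$ is large through wave packets of increasing size. A max-flow argument turns this into a Markov chain, which retains both $L^2$ orthogonality and the pointwise dispersive bound (§4). The entropies of the chain form a two-parameter array, which we call a *profile* (§5).

The dispersive bound says that the profile stays submodular after reflection in the diagonal. The diagonal corresponds to the scale of the uncertainty principle. The Furstenberg set theorem gives a differential inequality for limits of profiles, and submodularity allows us to integrate it without loss (§3).

The only deep input is the Furstenberg set theorem of Ren and Wang [RW], which builds on [OS1]. The flow lemma adapts an idea from Aaronson's work on hidden-variable theories [A]. Multi-parameter Lipschitz branching functions for point–line pairs were used by Cohen, Pohoata and Zakharov [CPZ]. The preservation of submodularity under partial minimisation is due to Topkis [T]. The form of Theorem 3 was suggested by the non-oscillatory tube estimates in [DW] and [WW].

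## 2. Consequences of Theorem 3

We use the standard bound
$$(\nu\times\nu)\{|y-y'|\le10/R\}\lesssim R^{-2}\int_{B_R}|\hat\nu|^2 \tag{1}$$
for finite positive measures $\nu$. To prove it, integrate $g(R(y-y'))$, where $g\ge1_{B_{10}}$ is a Schwartz function with $\hat g$ supported in $B_1$.

**Proof of Theorem 1.** After extending $\Phi$ slightly and changing variables affinely, we may assume that $\mu$ lies above a fixed compact subinterval of $(0,1)$ and that $\mu(B(y,r))\lesssim r^s$. Let $g\ge0$ be smooth, with integral $1$ and support in a sufficiently small ball about $0$. Define $f$ by $\hat f=\mu*R^2g(R\,\cdot)$.

Then $\hat f$ is supported in $\Gamma_R$, and $|f(z)|\gtrsim|\hat\mu(z)|$ on $B_R$. Also
$$\|f\|_2^2\le\|\hat f\|_\infty\|\hat f\|_1\lesssim R^{2-s}.$$
Put $m(\theta)=\int_{\theta\times\mathbb R}\hat f$. For $|\theta|\ge1/R$ we have $f_\theta^*\le m(\theta)\lesssim|\theta|^s$. Therefore
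$$S_{r,w}(f)^2\lesssim w^s\max_{|J|=r}m(J)\lesssim(rw)^s .$$
For $2\le p\le6$, Theorem 3 gives
$$\int_{B_R}|\hat\mu|^p\lesssim R^{1-s+\epsilon}\max_{1/R\le y\le1}y^{s(p-2)/2-1}=R^\epsilon\max\{R^{1-s},R^{2-ps/2}\}.$$
The case $p>6$ follows from the case $p=6$, since $|\hat\mu|\lesssim1$.

For sharpness we use the example of [O]. Let $\Phi(\xi)=\xi^2$ and $M=\lceil R^s\rceil$. For $0\le m<M$, spread mass $1/M$ uniformly on the arc above $[m/M,\,m/M+1/(100R)]$. The resulting measure satisfies $\mu(B(y,r))\lesssim r^s$.

By (1), $\int_{B_R}|\hat\mu|^2\gtrsim R^{2-s}$, so Hölder's inequality gives $\int_{B_R}|\hat\mu|^p\gtrsim R^{2-ps/2}$. Moreover, $|\hat\mu|\ge1/2$ within distance $1/100$ of $(M\mathbb Z\times M^2\mathbb Z)\cap B_{R/2}$. This set has $\gtrsim\max\{R^{1-s},R^{2-3s}\}$ points. ∎

**Proof of Corollary 2.** (a) Frostman's lemma gives non-zero $s_i'$-Frostman measures $\mu_i$ with compact support in $E_i$, where $s_i'\le s_i$ is arbitrarily close to $s_i$. Let $\nu=\mu_1*\mu_2*\mu_3$ and $e=\sum_i\min\{s_i',(1+s_i')/3\}$. Hölder's inequality and Theorem 1 with $p=6$ give $\int_{B_R}|\hat\nu|^2\lesssim R^{2-e+\epsilon}$. Hence $\nu$ has finite Riesz energy of every order in $(0,e)$, and its support has dimension at least $e$.

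If $E$ has Hausdorff and packing dimension $s$, then $\dim_H(E+E+E)\le3s$. If $E$ is the part of $\Gamma$ above a Borel additive subgroup $G\subset\mathbb R$ of dimension $s$ (see [EV]), then $E+E+E\subset G\times\mathbb R$ has dimension at most $1+s$. This proves sharpness.

(b) Spread mass $\delta^s$ uniformly on an arc of length $\delta$ through each point of $P$. This gives a constant multiple $\mu$ of an $s$-Frostman measure. Apply (1) to $\mu*\mu*\mu$ with $R=1/\delta$, and use Theorem 1 with $p=6$. ∎

The rest of the paper proves Theorem 3.

## 3. Profiles

Write $|P|_\delta$ for the $\delta$-covering number. A non-empty bounded set $P\subset\mathbb R^2$ is a *$(\delta,s,C)$-set* if $|P\cap B(y,r)|_\delta\le Cr^s|P|_\delta$ for all $y$ and all $r\ge\delta$. Put
$$\beta(s,d)=\min\{s+d,\ (3s+d)/2,\ s+1\}.$$

**Furstenberg set theorem** ([RW, Theorem 4.1], in the dual form stated in [OPP, §3]). *For $s\in(0,1]$, $d\in[0,2]$ and $\kappa>0$ there is $\eta=\eta(s,d,\kappa)>0$ such that the following holds for each fixed $C$ and all sufficiently small dyadic $\delta$. Let $\mathcal L\subset[-C,C]^2$ be a $(\delta,d,\delta^{-4\eta})$-set. For each $(m,c)\in\mathcal L$, let $P_{m,c}\subset[-C,C]^2$ be a $(\delta,s,\delta^{-4\eta})$-set within distance $C\delta$ of the line $x=mt+c$. Then $|\bigcup P_{m,c}|_\delta\ge\delta^{-\beta(s,d)+\kappa}$.*

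The sources use the unit square and tubes of width $\delta$. The constant $C$ is absorbed by rescaling, pigeonholing and decreasing $\eta$. We fix the function $\eta(s,d,\kappa)$ once and for all.

A function $\phi$ on a product of two ordered sets is *submodular* if
$$\phi(y\wedge y')+\phi(y\vee y')\le\phi(y)+\phi(y'),$$
where $\wedge$ and $\vee$ are the coordinatewise minimum and maximum. Equivalently, its increments in one variable are non-increasing in the other. On a grid it suffices to check this on unit squares.

**Definition.** Let $\mathcal D_n=\{(\ell,\rho)\in\mathbb Z^2:0\le\rho\le\ell\le n\}$. Consider functions $N,F:\mathcal D_n\to\mathbb R$ and numbers $a_1,\dots,a_n\in[0,1]$. Put
$$H=N+F,\qquad\phi(\ell,\rho)=2F(\ell,\rho)-\ell+\rho,\qquad\bar a=a_1+\dots+a_n,$$
and extend $\phi$ to $\{0,\dots,n\}^2$ by $\phi(\rho,\ell)=\phi(\ell,\rho)$. These data form an *$n$-profile* if the following hold.

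**(P1)** $|N(y)-N(y')|\le2|y-y'|_1$. Also $0\le N(\ell,\rho)-N(\ell+1,\rho-1)\le2$ whenever both terms are defined.

**(P2)** $\phi$ is submodular on $\{0,\dots,n\}^2$. Increasing either variable by $1$ decreases $\phi$ by at most $1$.

**(P3)** If $1\le\rho\le\ell$ and $\ell+\rho\le n$, then
$$a_{\ell+\rho}\le H(\ell,\rho-1)-H(\ell,\rho)\le1\qquad\text{and}\qquad H(\ell,\rho)\le H(\ell+1,\rho-1).$$

**(P4)** Let $s\in(0,1]$, $d\in[0,2]$, $\kappa>0$ and $\eta=\eta(s,d,\kappa)$. Suppose the integers $k,\rho,\ell$ satisfy $1/\eta\le k\le\rho\le\ell$ and $\ell+\rho\le n$. Suppose also that, for all $0\le i\le k$,
$$H(\ell,\rho-i)-H(\ell,\rho)\ge si-\eta k,\tag{2}$$
$$N(\ell+k-i,\rho-k+i)-N(\ell+k,\rho-k)\ge di-\eta k.\tag{3}$$
Then
$$N(\ell,\rho-k)-N(\ell+k,\rho-k)\ge(\beta(s,d)-\kappa)k .$$

**Proposition 4.** Let $\epsilon>0$ and let $n$ be sufficiently large. For every $n$-profile there is $(\ell,\rho)\in\mathcal D_n$ with $\ell+\rho\le n$ and
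$$\min\{\phi(\ell,\rho)-\phi(0,0),\ \ell+\rho\}\ge\bar a-\epsilon n .$$

We first prove a continuous lemma. The subscripts $\ell$ and $\rho$ denote partial derivatives in this section.

**Lemma 5.** Let $\psi:[0,1]^2\to\mathbb R$ be submodular and $1$-Lipschitz for $|\cdot|_1$. Let $a:[0,1]\to[0,1]$ be measurable. Suppose that, at almost every $(\ell,\rho)$ with $\ell+\rho<1$ and $a(\ell+\rho)>0$,
$$\psi_\ell+\psi_\rho\ge0\qquad\text{and}\qquad\max\{\psi_\ell,\psi_\rho\}\ge a(\ell+\rho).\tag{4}$$
Then $\max_{\ell+\rho\le1}\psi\ge\psi(0,0)+\int_0^1a$.

*Proof.* The function $g(\tau)=\max_{\ell+\rho\le\tau}\psi$ is Lipschitz and non-decreasing. It suffices to show that $g'(\tau)\ge a(\tau)$ for almost every $\tau\in(0,1)$ with $a(\tau)>0$. We may assume that $g'(\tau)$ exists and that $\tau$ is a Lebesgue point of $a$. By Fubini's theorem we may also assume that (4) holds at almost every point of the segment $\ell+\rho=\tau$.

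*Step 1: the maximum $g(\tau)$ is attained on this segment.* Let $\ell_0+\rho_0\le\tau$. By submodularity, $\psi_\ell$ is non-increasing in $\rho$ and $\psi_\rho$ is non-increasing in $\ell$, wherever these derivatives exist. Hence
$$\psi(\tau-\rho_0,\rho_0)-\psi(\ell_0,\rho_0)\ge\int_{\ell_0}^{\tau-\rho_0}\psi_\ell(\ell,\tau-\ell)\,d\ell,$$
$$\psi(\ell_0,\tau-\ell_0)-\psi(\ell_0,\rho_0)\ge\int_{\ell_0}^{\tau-\rho_0}\psi_\rho(\ell,\tau-\ell)\,d\ell .$$
The right sides have non-negative sum by (4). So one of the left sides is non-negative.

*Step 2: growth from a maximum point.* Choose $(\ell_0,\rho_0)$ on the segment with $\psi(\ell_0,\rho_0)=g(\tau)$. Fix $0<c<a(\tau)$. For small $h>0$ let
$$A=\{u\in[0,h]:\psi_\ell(\ell_0+u,\rho_0)<c\},\qquad B=\{v\in[0,h]:\psi_\rho(\ell_0,\rho_0+v)<c\}.$$
By submodularity, for almost every $(u,v)\in A\times B$ both partial derivatives are less than $c$ at $(\ell_0+u,\rho_0+v)$. Then (4) forces $a(\tau+u+v)<c$. Since $\tau$ is a Lebesgue point,
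$$|A||B|\le h\,|\{\tau'\in[\tau,\tau+2h]:a(\tau')<c\}|=o(h^2).$$
Thus $\min\{|A|,|B|\}=o(h)$. Integrating in the corresponding coordinate direction gives $g(\tau+h)\ge g(\tau)+ch-o(h)$. Let $h\to0$, and then $c\to a(\tau)$. ∎

**Proof of Proposition 4.** Suppose that the conclusion fails for a sequence of $n$-profiles with $n\to\infty$. Denote their functions by $N^n,H^n,\phi^n$. The axioms are unchanged if constants are added to $N$ and $F$, so we assume $N^n(0,0)=\phi^n(0,0)=0$.

*Regularisation.* On $\{0,\dots,n\}^2$ define
$$\psi^n(y)=\min_{y'}\{\phi^n(y')+|y-y'|_1\}.$$
This function is symmetric and $1$-Lipschitz, and $\psi^n\le\phi^n$. It is also submodular. To see this, take minimisers for two given points and use their meet and join as competitors. Then apply (P2) and, in each coordinate, the inequality
$$|u\wedge v-u'\wedge v'|+|u\vee v-u'\vee v'|\le|u-u'|+|v-v'|.$$

By the second part of (P2), replacing $y'$ by $y'\wedge y$ does not increase the expression being minimised. So there is always a minimiser with $y'\le y$ coordinatewise. In particular, $\psi^n(0,0)=0$. Every minimiser is a *contact point*, meaning that $\psi^n(y')=\phi^n(y')$. This follows from $\psi^n(y)\le\psi^n(y')+|y-y'|_1$.

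On $\mathcal D_n$ put $G^n=N^n+\frac12(\psi^n+\ell-\rho)$. Then $G^n\le H^n$, with equality at contact points.

*Passage to the limit.* By Arzelà–Ascoli, along a subsequence the functions $n^{-1}\psi^n(n\,\cdot)$, $n^{-1}N^n(n\,\cdot)$ and $n^{-1}G^n(n\,\cdot)$ converge uniformly on their grids to Lipschitz functions $\psi$, $N$ and $G$. We may also assume that the step functions $\tau\mapsto a_{\lceil n\tau\rceil}$ converge weak-$*$ to some $a:[0,1]\to[0,1]$. The function $\psi$ is symmetric, submodular and $1$-Lipschitz, and
$$\psi=2G-2N-\ell+\rho\qquad(\rho\le\ell).\tag{5}$$

*Verification of (4).* By symmetry and Rademacher's theorem, it suffices to consider a point $y=(\ell,\rho)$ with the following properties:

- $0<\rho<\ell$ and $\tau=\ell+\rho<1$;
- $\psi$ and $N$ are differentiable at $y$;
- $\tau$ is a Lebesgue point of $a$, and $a(\tau)>0$.

If one partial derivative of $\psi$ at $y$ equals $1$, then (4) holds, because the other is at least $-1$. So assume that both are less than $1$.

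We claim that there are contact points $y_n$ with $y_n/n\to y$. Let $y_n\le\lfloor ny\rfloor$ be a minimiser for $\lfloor ny\rfloor$. Any limit point $y'$ of $y_n/n$ satisfies $y'\le y$ and $\psi(y)-\psi(y')=|y-y'|_1$. Since $\psi$ is $1$-Lipschitz, it is affine on the segment $[y',y]$. Hence $\nabla\psi(y)\cdot(y-y')=|y-y'|_1$. Both partial derivatives are less than $1$, so $y'=y$, as claimed.

At these contact points,
$$G^n(y_n+q)-G^n(y_n)\le H^n(y_n+q)-H^n(y_n)\tag{6}$$
whenever $y_n+q\in\mathcal D_n$. Take $q=(0,k)$, $(0,-k)$ and $(-k,k)$, where $k=\lfloor hn\rfloor$ and $h>0$ is small. Bound the right side of (6) using (P3). Letting $n\to\infty$ and then $h\to0$, we obtain at $y$
$$s:=-G_\rho\in[a(\tau),1],\qquad G_\ell\ge G_\rho=-s .$$
By (P1), $d:=N_\rho-N_\ell$ lies in $[0,2]$.

Fix $\kappa>0$. If $h$ is sufficiently small and $n$ is then sufficiently large, the hypotheses of (P4) hold at $y_n$ with $k=\lfloor hn\rfloor$. Indeed, (2) follows from (6) and the differentiability of $G$ at $y$, and (3) follows from the differentiability of $N$ at $y$. Apply (P4), and let $n\to\infty$, $h\to0$ and $\kappa\to0$, in that order. This gives
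$$D:=-N_\ell\ge\beta(s,d).$$

On the other hand, (5) gives
$$\psi_\rho=1+2(D-s-d),\qquad\psi_\ell\ge1+2(D-s-1).$$
Both derivatives are less than $1$, so $D<s+d$ and $D<s+1$. Therefore $D\ge(3s+d)/2$, and
$$\psi_\ell+\psi_\rho\ge2(2D-2s-d)\ge2s\ge2a(\tau).$$
This proves (4).

*Conclusion.* By Lemma 5 and symmetry, for large $n$ there is $(\ell,\rho)\in\mathcal D_n$ with $\ell+\rho\le n$ and $\psi^n(\ell,\rho)\ge\bar a-\epsilon n$. But $\psi^n(\ell,\rho)\le\min\{\phi^n(\ell,\rho),\ell+\rho\}$. This contradicts the choice of the profiles. ∎

## 4. A random chain of wave packets

Fix $p\in[2,6]$ and $\epsilon>0$, and fix $n$ as in Proposition 4. From now on, constants may depend on $n$.

We may assume that $R=\Delta^n$, where $\Delta$ is a large power of $2$. Indeed, replacing $R$ by the largest such number not exceeding it preserves the support hypothesis, and multiplies $M_p(f)$ by at most $2^n$. For bounded $R$, Theorem 3 follows from $S_{1,1}(f)=\|f\|_\infty$.

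Put $W=(\log\Delta)^3$. A quantity is *negligible* if it is $O_M(\Delta^{-M})$ for every $M$.

### 4.1. Wave packet coefficients

Fix a function $\chi$ on $\mathbb R^2$ such that $\hat\chi=1$ on $[-\frac14,\frac14]^2$, $\hat\chi$ is supported in $[-\frac12,\frac12]^2$, and $|\chi(y)|\lesssim\exp(-|y|^{1/2})$. One can take $\hat\chi$ to be a suitable Gevrey bump function.

For $0\le j\le n$ let $D_j=\min\{\Delta^{2j},R\}$. For a dyadic interval $\theta$ of length $\Delta^{-j}$, define
$$A_\theta(y_1,y_2)=c_0\,(\Delta^jy_1-v_\theta D_jy_2,\ D_jy_2),\qquad\gamma_\theta=(\xi_\theta,\Phi(\xi_\theta)).$$
Then $\|A_\theta y\|_\theta=c_0|y|_1$. By Taylor's theorem, if $c_0=c_0(\Phi)>0$ is small, the function
$$y\mapsto e^{-2\pi i\gamma_\theta\cdot A_\theta y}f_\theta(A_\theta y)$$
has Fourier support in $[-\frac14,\frac14]^2$.

Let $\mathbb T_j$ be the set of pairs $T=(\theta_T,z_T)$ with $|\theta_T|=\Delta^{-j}$ and $z_T=(x_T,t_T)\in A_{\theta_T}\mathbb Z^2$. Writing $\theta=\theta_T$, put
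$$u_T=\Delta^{j/2}f_\theta(z_T),\qquad\chi_T(z)=e^{2\pi i\gamma_\theta\cdot(z-z_T)}\chi(A_\theta^{-1}(z-z_T)).$$
The sampling theorem and Plancherel's theorem give
$$f_\theta=\Delta^{-j/2}\sum_{T:\ \theta_T=\theta}u_T\chi_T,\qquad\sum_{T\in\mathbb T_j}|u_T|^2=c_0^{-2}D_j^{-1}\|f\|_2^2.\tag{7}$$
Since $f_\theta=\sum_{\theta'\subset\theta}f_{\theta'}$, for $T\in\mathbb T_j$ with $j<n$ we have
$$u_T=\sum_{T'\in\mathbb T_{j+1}}U_{TT'}u_{T'},\qquad U_{TT'}=\Delta^{-1/2}\chi_{T'}(z_T)\,1_{\theta_{T'}\subset\theta_T}.$$
Clearly $|U_{TT'}|\lesssim\Delta^{-1/2}$ and $\sum_{T'}|U_{TT'}|\lesssim\Delta^{1/2}$.

**Lemma 6.** For each $j<n$ and each $t$, the submatrix of $U$ with rows $\{T\in\mathbb T_j:t_T=t\}$ has $\ell^2$ operator norm $O(1)$.

*Proof.* The matrix is block diagonal in $\theta_T$, so fix $\theta_T=\theta$. Let $(c_{T'})$ be finitely supported. For each $\theta'\subset\theta$ of length $\Delta^{-j-1}$, put $g_{\theta'}(x)=\sum_{\theta_{T'}=\theta'}c_{T'}\chi_{T'}(x,t)$. The decay of $\chi$ and Cauchy–Schwarz give
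$$\|g_{\theta'}\|_{L^2(\mathbb R)}^2\lesssim\Delta^{j+1}\sum_{\theta_{T'}=\theta'}|c_{T'}|^2.$$

The spectrum of $g_{\theta'}$ lies within $O(\Delta^{-j-1})$ of $\xi_{\theta'}$, so these spectra have bounded overlap. Hence $g=\sum g_{\theta'}$ satisfies $\|g\|_2^2\lesssim\Delta^{j+1}\sum|c_{T'}|^2$. The spectrum of $g$ lies in an interval of length $O(\Delta^{-j})$, and the points $x_T$ are $c_0\Delta^j$-separated. Therefore
$$\sum_T|(Uc)_T|^2=\Delta^{-1}\sum_T|g(x_T)|^2\lesssim\Delta^{-j-1}\|g\|_2^2\lesssim\sum|c_{T'}|^2.\qquad∎$$

Normalise $f\ne0$ so that $\max_{T\in\mathbb T_n}|u_T|=1$. Then $|u_T|\lesssim R^{1/2}$ at every level, and $S_{1,1/R}(f)\ge R^{-1/2}$.

Next we remove the tails. Call $T'\in\mathbb T_{j+1}$ a *successor* of $T\in\mathbb T_j$ if $\theta_{T'}\subset\theta_T$ and $\|z_T-z_{T'}\|_{\theta_{T'}}\le W$. Each $T$ has $O(W^2)$ successors for each of the $\Delta$ choices of $\theta_{T'}$. Let $\tilde U_{TT'}=U_{TT'}$ if $T'$ is a successor of $T$, and $\tilde U_{TT'}=0$ otherwise.

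On the rows with a fixed value of $t_T$, the matrix $U-\tilde U$ has negligible absolute row and column sums. By Schur's test, Lemma 6 holds for $\tilde U$ as well. Set $\tilde u_T=u_T$ on $\mathbb T_n$, and define recursively
$$\tilde u_T=\sum_{T'}\tilde U_{TT'}\tilde u_{T'}.$$
Then $\tilde u_T-u_T$ is negligible, uniformly in $T$.

### 4.2. Reduction to a level set

Let $Q$ be a half-open square of the grid $R\mathbb Z^2$, and let $\lambda\ge R^{-1/2}$. Put
$$Y=\{T\in\mathbb T_0:z_T\in Q,\ \lambda\le|u_T|<2\lambda\},\qquad\mathcal E_Q=\sum_{\substack{T\in\mathbb T_n\\ \operatorname{dist}(z_T,Q)\le W^2R}}|u_T|^2 .$$

**Proposition 7.** If $\Delta$ is sufficiently large, independently of $f$, $Q$ and $\lambda$, then
$$\lambda^p|Y|\le R^{1+2\epsilon}M_p(f)\,\mathcal E_Q .$$

**Proposition 7 implies Theorem 3.** By (7) with $j=0$, we have $\int|f|^p\lesssim\sum_{T\in\mathbb T_0}|u_T|^p$. The terms with $|u_T|<R^{-1/2}$ contribute
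$$\lesssim S_{1,1/R}(f)^{p-2}\|f\|_2^2\le M_p(f)\|f\|_2^2.$$
The other terms involve $O(\log R)$ values of $\lambda$. By (7) with $j=n$, we have $\sum_Q\mathcal E_Q\lesssim W^4R^{-1}\|f\|_2^2$. Summing over $Q$ and $\lambda$ proves Theorem 3, with $3\epsilon$ in place of $\epsilon$. ∎

Suppose from now on that Proposition 7 fails along a sequence $(\Delta,f,Q,\lambda)$ with $\Delta\to\infty$. In particular, $Y\ne\emptyset$. The notation $o(1)$ refers to this sequence, with $n$ fixed.

### 4.3. The flow

**Lemma 8.** Let $V$ be a finite complex matrix with operator norm at most $B$, and let $y=Vx$. There are numbers $\pi_{ik}\ge0$ such that
$$\sum_k\pi_{ik}=|y_i|^2,\qquad\sum_i\pi_{ik}\le B^2|x_k|^2,\qquad\pi_{ik}\le2|y_i||V_{ik}||x_k| .$$

*Proof.* Consider the network with the following edges:

- from the source to each row $i$, with capacity $|y_i|^2$;
- from row $i$ to column $k$, with capacity $2|y_iV_{ik}x_k|$;
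- from each column $k$ to the sink, with capacity $B^2|x_k|^2$.

Take a cut whose source side contains the set of rows $I$ and the set of columns $J$. With subscripts denoting restrictions,
$$\|y_I\|^2=\langle Vx_J,y_I\rangle+\langle Vx_{J^c},y_I\rangle\le\tfrac12\|y_I\|^2+\tfrac12B^2\|x_J\|^2+\sum_{i\in I,\,k\notin J}|y_iV_{ik}x_k| .$$
So the capacity of the cut satisfies
$$\|y_{I^c}\|^2+2\sum_{i\in I,\,k\notin J}|y_iV_{ik}x_k|+B^2\|x_J\|^2\ge\|y\|^2 .$$
By the max-flow min-cut theorem, some flow saturates every edge leaving the source. Let $\pi_{ik}$ be its value on the edge from $i$ to $k$. ∎

Let $Y_0=Y$, and let $Y_{j+1}$ be the finite set of all successors of elements of $Y_j$. For each $j<n$ and each $t$, apply Lemma 8 to $\tilde U$, with rows $\{T\in Y_j:t_T=t\}$, columns $Y_{j+1}$, and vector $x=(\tilde u_{T'})$. Here $B=O(1)$. This defines $\pi_{TT'}$ for all $T\in Y_j$ and $T'\in Y_{j+1}$.

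Define a Markov chain $\omega=(T_0,\dots,T_n)$ by choosing $T_0$ uniformly from $Y$ and setting
$$\mathbb P(T_{j+1}=T'\mid T_j=T)=\frac{\pi_{TT'}}{|\tilde u_T|^2}\lesssim\Delta^{-1/2}\frac{|\tilde u_{T'}|}{|\tilde u_T|}.\tag{8}$$
The chain moves only to successors, and never visits a packet with $\tilde u_T=0$. Our sample space is the set of paths of positive probability. It has at most $R^4$ elements.

For a random variable $X$, let $p_X(\omega)=\mathbb P(X=X(\omega))$. Write $t_j=t_{T_j}$, and define
$$\Xi_j=\frac{p_{(T_{j+1},t_j)}}{|\tilde u_{T_{j+1}}|^2}\cdot\frac{|\tilde u_{T_j}|^2}{p_{T_j}}.$$
The column bound in Lemma 8 gives
$$\mathbb E\,\Xi_j\le\sum_{T',t}\frac{\mathbb P(T_{j+1}=T',\,t_j=t)}{|\tilde u_{T'}|^2}\sum_{T:\ t_T=t}\pi_{TT'}\le B^2,$$
where the outer sum runs over the values of $(T_{j+1},t_j)$.

Also, (8) and the count of successors show that $|\tilde u_{T_{j+1}}|<\Delta^{-1}|\tilde u_{T_j}|$ has probability $O(\Delta^{-1/2}W^2)$. By Markov's inequality, there is therefore an event $\Omega'$ of probability at least $1/2$ on which
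$$\Xi_j\le4nB^2\quad(j<n),\qquad R^{-2}\le|\tilde u_{T_j}|\lesssim R^{1/2}\quad(j\le n).\tag{9}$$
In particular, $|\tilde u_{T_j}|\sim|u_{T_j}|$ on $\Omega'$.

## 5. The profile of the chain

### 5.1. Geometric variables

Write $\theta_j=\theta_{T_j}$ and $z(\omega)=(x,t)=z_{T_0}$. For $0\le k\le2n$ and $(\ell,\rho)\in\mathcal D_n$, define the random variables
$$I_k=\lfloor t/\Delta^k\rfloor,\qquad K_{\ell,\rho}=\big(\theta_\rho,\ I_{\ell+\rho},\ \lfloor(x+v_{\theta_\rho}t)/\Delta^\ell\rfloor\big).$$
Thus $K_{\ell,\rho}$ records a direction to accuracy $\Delta^{-\rho}$, together with a $\Delta^\ell\times\Delta^{\ell+\rho}$ parallelogram in that direction containing $z$. Since $z\in Q$, the variable $I_k$ is constant for $k\ge n$.

Write $X'\preceq X$ if each value of $X$ is compatible with at most $\Delta^{o(1)}$ values of $X'$. Write $X\equiv X'$ if this holds in both directions. The bound $|v_{\theta'}-v_\theta|\lesssim|\theta|$ for $\theta'\subset\theta$ gives, whenever the indices are in range,
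$$K_{\ell+1,\rho}\preceq K_{\ell,\rho},\qquad K_{\ell+1,\rho-1}\preceq K_{\ell,\rho},\tag{10}$$
$$(K_{\ell,\rho-1},\theta_\rho)\equiv(K_{\ell,\rho},I_{\ell+\rho-1}).\tag{11}$$
For (11), note that $\theta_\rho$ and $I_{\ell+\rho-1}$ determine $(v_{\theta_\rho}-v_{\theta_{\rho-1}})t$ up to an error $O(\Delta^\ell)$. In each relation in (10), a value of the variable on the left is compatible with $O(\Delta^2)$ values of $K_{\ell,\rho}$.

We also have $\|\cdot\|_{\theta'}\lesssim\|\cdot\|_\theta$ for $\theta'\subset\theta$. Summing along the chain gives
$$\|z-z_{T_j}\|_{\theta_j}\lesssim W,\qquad\text{and hence}\qquad T_j\equiv K_{j,j},\quad t_j\equiv I_{2j}.\tag{12}$$
For $2j>n$, the last two relations use $z\in Q$.

### 5.2. Uniformisation

Let $\mathcal X$ be the family of all tuples, without repetition, of the variables $T_j,t_j,\theta_j,I_k,K_{\ell,\rho}$. Its size depends only on $n$.

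Discard from $\Omega'$ the paths of probability less than $R^{-5}$. By dyadic pigeonholing, there is $Z_0\subset\Omega'$ with $q=\mathbb P(Z_0)\ge(\log\Delta)^{-O(1)}$ on which each $p_X$, $X\in\mathcal X$, and each $|u_{T_j}|$ is constant up to a factor $2$.

Now repeatedly delete from $Z_0$ any fibre $\{X=X(\omega)\}$, $X\in\mathcal X$, whose surviving part is non-empty and has probability less than $q\,p_X(\omega)/(2|\mathcal X|)$. Each fibre is deleted at most once, so the total loss is at most $q/2$. Call the remaining set $Z$.

After passing to a subsequence, there are real numbers $\mathbf h(X)$ and $b_j$ such that, uniformly for $\omega\in Z$,
$$p_X(\omega)=\Delta^{-\mathbf h(X)+o(1)},\qquad\mathbb P(Z\cap\{X=X(\omega)\})=\Delta^{-\mathbf h(X)+o(1)},\qquad|u_{T_j}|^2=\Delta^{b_j+o(1)}.$$
Put $\mathbf h(X'\mid X)=\mathbf h(X,X')-\mathbf h(X)$. The middle formula gives the following counting rule.

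**(C)** The variable $X$ takes $\Delta^{\mathbf h(X)+o(1)}$ values on $Z$. On *every* non-empty fibre of $X$ in $Z$, the variable $X'$ takes $\Delta^{\mathbf h(X'\mid X)+o(1)}$ values.

It follows that $\mathbf h$ obeys the usual rules of entropy. Conditional entropies are non-negative, and further conditioning cannot increase them. If $X'\preceq X$, then $\mathbf h(X'\mid X)=0$ and $\mathbf h(X''\mid X)\le\mathbf h(X''\mid X')$. Equivalent variables can be substituted for one another.

### 5.3. Definition of the profile, and (P1)–(P3)

For $(\ell,\rho)\in\mathcal D_n$ define
$$N(\ell,\rho)=\mathbf h(K_{\ell,\rho}),\qquad\sigma(\ell,\rho)=\mathbf h(\theta_{\rho+1}\mid K_{\ell,\rho}),\qquad\alpha(\ell,\rho)=\mathbf h(I_{\ell+\rho-1}\mid K_{\ell,\rho}).$$
Here $\sigma$ is defined for $\rho<n$, and $\alpha$ for $\ell+\rho\ge1$. Both take values in $[0,1]$. Put
$$F(\ell,\rho)=b_\ell+\sum_{i=\rho}^{\ell-1}\sigma(\ell,i),\qquad a_k=\alpha(\lceil k/2\rceil,\lfloor k/2\rfloor)\quad(1\le k\le2n).$$
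Note that $a_k=0$ for $k>n$. Define $H$, $\phi$ and $\bar a$ as in §3.

By (10),
$$\sigma(\ell+1,\rho)\ge\sigma(\ell,\rho),\qquad\alpha(\ell+1,\rho-1)\ge\alpha(\ell,\rho).\tag{13}$$
By (11), $N(\ell,\rho-1)+\sigma(\ell,\rho-1)=N(\ell,\rho)+\alpha(\ell,\rho)$. This identity, together with (10) and the $O(\Delta^2)$ bound above, proves **(P1)**. The identity can also be written as
$$H(\ell,\rho-1)-H(\ell,\rho)=\alpha(\ell,\rho)\qquad(1\le\rho\le\ell).\tag{14}$$

The flow supplies two further inequalities.

*Dispersion.* We have $T_{j+1}\preceq(T_j,\theta_{j+1})$, so (12) gives $\mathbf h(T_{j+1}\mid T_j)=\sigma(j,j)$. On $Z$, the transition probability in (8) equals $p_{(T_j,T_{j+1})}/p_{T_j}=\Delta^{-\sigma(j,j)+o(1)}$. Therefore
$$2\sigma(j,j)-1\ge b_j-b_{j+1}.\tag{15}$$

*Orthogonality.* The bound on $\Xi_j$ in (9) gives $\mathbf h(T_j)+b_j\le\mathbf h(T_{j+1},t_j)+b_{j+1}$. By (12), the chain rule and (11),
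$$\begin{aligned}\mathbf h(T_{j+1},t_j)&=N(j+1,j+1)+\mathbf h(I_{2j+1}\mid K_{j+1,j+1})+\mathbf h(I_{2j}\mid K_{j+1,j+1},I_{2j+1})\\&\le N(j+1,j+1)+\alpha(j+1,j+1)+\alpha(j+1,j).\end{aligned}$$
Thus
$$H(j,j)\le H(j+1,j+1)+a_{2j+2}+a_{2j+1}\qquad(0\le j<n).\tag{16}$$

**Proof of (P2).** For $\rho<\ell$ we have $\phi(\ell,\rho+1)-\phi(\ell,\rho)=1-2\sigma(\ell,\rho)$. By (13) and symmetry, $\phi$ is submodular on every unit square whose interior misses the diagonal. On a diagonal square, (13) and (15) give
$$\phi(j,j+1)=\phi(j+1,j)=2b_{j+1}+2\sigma(j+1,j)-1\ge b_j+b_{j+1}=\tfrac12\big(\phi(j,j)+\phi(j+1,j+1)\big).$$
So $\phi$ is submodular on the whole grid. Consequently, for all $\ell$ and all $\rho<n$,
$$\phi(\ell,\rho+1)-\phi(\ell,\rho)\ge\phi(n,\rho+1)-\phi(n,\rho)=1-2\sigma(n,\rho)\ge-1 .$$
Symmetry gives the same bound in the other variable. ∎

**Proof of (P3).** By (13), $a_{\ell+\rho}\le\alpha(\ell,\rho)\le1$. Together with (14), this is the first assertion.

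For the second, (14) shows that (16) with $j=\ell\ge1$ reads $H(\ell,\ell)\le H(\ell+1,\ell-1)$. This is the case $\rho=\ell$. Decreasing $\rho$ by one changes $H(\ell+1,\rho-1)-H(\ell,\rho)$ by $\alpha(\ell+1,\rho-1)-\alpha(\ell,\rho)$, which is non-negative by (13). ∎

### 5.4. Proof of (P4)

Let $s,d,\kappa,\eta,\ell,\rho,k$ satisfy the hypotheses of (P4). Put $\delta=\Delta^{-k}$, so that $\Delta\le\delta^{-\eta}$. For $0\le i\le k$, abbreviate
$$K^i=K_{\ell+k-i,\,\rho-k+i},\qquad N_i=\mathbf h(K^i).$$
By (10), $K^0\preceq K^1\preceq\dots\preceq K^k=K_{\ell,\rho}$.

Fix $\omega_*\in Z$. Write $z(\omega_*)=(x_*,t_*)$, $\theta_*=\theta_{\rho-k}(\omega_*)$ and $v_*=v_{\theta_*}$. We use the coordinates
$$x'=\Delta^{-\ell-k}\big(x-x_*+v_*(t-t_*)\big),\qquad t'=\Delta^{-\ell-\rho}(t-t_*).$$
In these coordinates, the parallelograms of $K^0$ with direction $\theta_*$ are unit squares. Those of $K_{\ell,\rho-k}$ with direction $\theta_*$ are $\delta$-squares.

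*The lines.* In the fibre $Z\cap\{K^0=K^0(\omega_*)\}$, choose one path $\omega$ for each value of $K^k$. By (C), there are $\Delta^{N_k-N_0+o(1)}$ chosen paths. To each of them associate the line through $z(\omega)=(x,t)$ with direction $(-v_{\theta_\rho(\omega)},1)$. Its equation is $x'=mt'+c$, where
$$m=\Delta^{\rho-k}(v_*-v_{\theta_\rho(\omega)}),\qquad c=\Delta^{-\ell-k}\big(x-x_*+v_{\theta_\rho(\omega)}(t-t_*)\big).$$
Both $m$ and $c$ are $O(1)$. Let $\mathcal L$ be the set of these pairs $(m,c)$.

Consider the chosen paths for which $(m,c)$ lies in a given ball of radius $\Delta^{-i}$, where $0\le i\le k$. Since $|\Phi''|\gtrsim1$, they have $O(1)$ values of $\theta_{\rho-k+i}$. This is where curvature is used. They all have the same $I_{\ell+\rho}$, and
$$x-x_*+v_{\theta_{\rho-k+i}}(t-t_*)=\Delta^{\ell+k}c+O(\Delta^{\ell+k-i}).$$
So they have $O(1)$ values of $K^i$.

By (C) and (3), their proportion among all chosen paths is at most
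$$\Delta^{N_0-N_i+o(1)}\le\Delta^{-di}\delta^{-\eta-o(1)}.$$
The case $i=k$ also shows that each $\delta$-ball corresponds to $O(1)$ chosen paths. Intermediate radii cost a factor of at most $\Delta^2\le\delta^{-2\eta}$. Hence $\mathcal L$ is a $(\delta,d,\delta^{-4\eta})$-set for large $\Delta$.

*The points on a line.* Fix a chosen path $\omega$. We build a tree of depth $k$ with root $\omega^0=\omega$. The children of a vertex $\omega^i$ are paths $\omega^{i+1}\in Z$ with
$$K_{\ell,\rho-i}(\omega^{i+1})=K_{\ell,\rho-i}(\omega^i),$$
one for each possible value of $I_{\ell+\rho-i-1}$. By (C), every vertex at depth $i$ has $\Delta^{\alpha(\ell,\rho-i)+o(1)}$ children. Let $P_\omega$ be the set of points $z(\omega^k)$, over all leaves $\omega^k$, written in the new coordinates.

All descendants of a vertex $\omega^i$ share its value of $I_{\ell+\rho-i}$, and distinct vertices at depth $i$ have distinct values. These values correspond to $t'$-intervals of length $\Delta^{-i}$. By (14) and (2), the proportion of $P_\omega$ in a ball of radius $\Delta^{-i}$ is therefore at most
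$$\Delta^{H(\ell,\rho)-H(\ell,\rho-i)+o(1)}\le\Delta^{-si}\delta^{-\eta-o(1)}.$$
Each $\delta$-ball contains $O(1)$ points of $P_\omega$. So $P_\omega$ is a $(\delta,s,\delta^{-4\eta})$-set.

By induction, $\theta_{\rho-i}(\omega^i)=\theta_{\rho-i}(\omega)$. Thus the step from $z(\omega^i)$ to $z(\omega^{i+1})$ changes $x+v_{\theta_\rho(\omega)}t$ by at most
$$\Delta^\ell+O(\Delta^{-\rho+i}\Delta^{\ell+\rho-i})=O(\Delta^\ell).$$
Hence $P_\omega$ lies in $\{|t'|\le1\}$, within distance $O(\delta)$ of the line associated with $\omega$.

*The union.* All leaves of all the trees have $\theta_{\rho-k}=\theta_*$, and their points lie in a bounded region in the new coordinates. So they have $O(1)$ values of $K^0$. By (C), they have at most $\Delta^{N(\ell,\rho-k)-N_0+o(1)}$ values of $K_{\ell,\rho-k}$. Each such value corresponds to a $\delta$-square. The Furstenberg set theorem now gives
$$\Delta^{(\beta(s,d)-\kappa)k}\le\Big|\bigcup_\omega P_\omega\Big|_\delta\le\Delta^{N(\ell,\rho-k)-N(\ell+k,\rho-k)+o(1)}.$$
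This proves (P4). ∎

We have shown that $(N,F,a_1,\dots,a_n)$ is an $n$-profile.

### 5.5. The square functions control the profile

**Lemma 9.** Let $(\ell,\rho)\in\mathcal D_n$, $r=\Delta^{-\rho}$ and $w=\Delta^{-\ell}$. Then
$$S_{r,w}(f)^2\ge\Delta^{F(\ell,\rho)-\ell-o(1)}.$$

*Proof.* Fix $\omega^\rho\in Z$ and build a tree with this root. For $\rho\le i<\ell$, the children of $\omega^i$ are paths $\omega^{i+1}\in Z$ with $K_{\ell,i}(\omega^{i+1})=K_{\ell,i}(\omega^i)$, one for each possible value of $\theta_{i+1}$. By (C), there are $\Delta^{F(\ell,\rho)-b_\ell+o(1)}$ leaves $\omega^\ell$. Their intervals $\theta_\ell(\omega^\ell)$ are distinct, and all lie in $J=\theta_\rho(\omega^\rho)$.

Fix a leaf and put $\theta=\theta_\ell(\omega^\ell)$. Along its branch, $\theta\subset\theta_i(\omega^i)$. Each difference $(x,t)=z(\omega^{i+1})-z(\omega^i)$ satisfies
$$|t|\le\min\{\Delta^{\ell+i},R\}\le D_\ell,\qquad|x+v_\theta t|\le\Delta^\ell+O(\Delta^{-i})|t|\lesssim\Delta^\ell .$$
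Together with (12), this gives $\|z(\omega^\rho)-z_T\|_\theta\lesssim W$ for $T=T_\ell(\omega^\ell)$. Therefore
$$f_\theta^*(z(\omega^\rho))^2\gtrsim W^{-200}\Delta^{-\ell}|u_T|^2=\Delta^{b_\ell-\ell+o(1)}.$$
Summing over the leaves proves the lemma. ∎

## 6. Proof of Proposition 7

Since $T_0$ is uniform on $Y$, we have
$$|Y|=\Delta^{N(0,0)+o(1)},\qquad\lambda^2=\Delta^{b_0+o(1)},\qquad\phi(0,0)=2b_0 .$$
By (C) and (12), the variable $T_n$ takes $\Delta^{N(n,n)+o(1)}$ values on $Z$. All of them occur in the sum defining $\mathcal E_Q$. Thus $\mathcal E_Q\ge\Delta^{H(n,n)-o(1)}$.

Summing (16) over $j$ gives $H(0,0)\le H(n,n)+\bar a$. Hence
$$\lambda^2|Y|\le\Delta^{\bar a+o(1)}\mathcal E_Q.\tag{17}$$

Let $(\ell,\rho)$ be the point given by Proposition 4. Put $r=\Delta^{-\rho}$ and $w=\Delta^{-\ell}$, so that $w\le r$ and $rw\ge1/R$. Let $\vartheta=(p-2)/4\in[0,1]$. Since $F(\ell,\rho)-\ell=\frac12(\phi(\ell,\rho)-\ell-\rho)$, Lemma 9 and Proposition 4 give
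$$\begin{aligned}R\,M_p(f)\ \ge\ \frac{S_{r,w}(f)^{p-2}}{rw}\ &\ge\ \Delta^{\vartheta\phi(\ell,\rho)+(1-\vartheta)(\ell+\rho)-o(1)}\\&\ge\ \Delta^{\vartheta\phi(0,0)+\bar a-\epsilon n-o(1)}\ =\ \lambda^{p-2}\Delta^{\bar a}R^{-\epsilon-o(1)}.\end{aligned}$$
Combining this with (17), we obtain
$$\lambda^p|Y|\le R^{1+\epsilon+o(1)}M_p(f)\,\mathcal E_Q .$$
For large $\Delta$, this contradicts the assumed failure of Proposition 7. This proves Proposition 7, and with it Theorem 3, Theorem 1 and Corollary 2. ∎
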